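\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[capitalize]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\defin}[1]{\emph{#1}}
\newcommand{\setN}{\mathbb{N}}
\newcommand{\setR}{\mathbb{R}}
\newcommand{\setC}{\mathbb{C}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\polyP}{\mathcal{P}}
\newcommand{\horn}{\mathcal{H}}
\newcommand{\xvec}{\mathbf{x}}
\newcommand{\wvec}{\mathbf{w}}
\newcommand{\kvec}{\mathbf{k}}
\newcommand{\lvec}{\mathbf{l}}
\newcommand{\uvec}{\mathbf{u}}
\newcommand{\vvec}{\mathbf{v}}
\newcommand{\pvec}{\mathbf{p}}
\newcommand{\qvec}{\mathbf{q}}
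\newcommand{\evec}{\mathbf{e}}
\newcommand{\alphavec}{{\boldsymbol\alpha}}
\newcommand{\betavec}{{\boldsymbol\beta}}
\newcommand{\gammavec}{{\boldsymbol\gamma}}
\newcommand{\deltavec}{{\boldsymbol\delta}}
\newcommand{\lambdavec}{{\boldsymbol\lambda}}
\newcommand{\muvec}{{\boldsymbol\mu}}
\newcommand{\nuvec}{{\boldsymbol\nu}}
\newcommand{\tauvec}{{\boldsymbol\tau}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\codim}{codim}

\title[Log-concavity and integer decomposition]{Littlewood--Richardson coefficients,
log-concavity and the integer decomposition property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Littlewood--Richardson coefficients are log-concave in every root direction.
Thus Okounkov's log-concavity conjecture, which is false in general,
holds whenever only two parts of the three partitions are varied.
More generally, the coefficients form a Lorentzian polynomial on every interval
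in Young's lattice that is a product of chains.
The same is true for the lattice point counts of Gelfand--Tsetlin polytopes,
as functions of both shape and weight, and for Gromov--Witten invariants of Grassmannians.

We deduce an integer decomposition property for the Littlewood--Richardson cone
which extends the saturation theorem.
Finally, we confirm a conjecture of Alexandersson on
Gelfand--Tsetlin polytopes that are unimodular simplices.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Kostka numbers count the lattice points in Gelfand--Tsetlin polytopes,
and Littlewood--Richardson coefficients count the lattice points in hive polytopes \cite{KT}.
These polytopes can have non-integral vertices \cite{DM},
so it is not clear how much of their convexity is inherited by the lattice points.
Alexandersson \cite{A} studied this through the integer decomposition property
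for Gelfand--Tsetlin polytopes, and asked what can be said for hive polytopes.

A quantitative form of the same problem is due to Okounkov \cite{O}.
Write $c(\tauvec)=c^{\nuvec}_{\lambdavec\muvec}$ for a triple of partitions
$\tauvec=(\lambdavec,\muvec,\nuvec)$. In analogy with the Brunn--Minkowski inequality,
he conjectured that
\begin{equation}\label{eq:okounkov}
c(\tauvec)^2 \geq c(\tauvec+\deltavec)\,c(\tauvec-\deltavec)
\end{equation}
for all $\deltavec$. Chindris, Derksen and Weyman \cite{CDW} found counterexamples.
Later, Huh, Matherne, M\'esz\'aros and St.~Dizier \cite{HMMS} proved the inequality for Kostka numbers,
when the shape is fixed and the weight moves along a root.

Call $\deltavec$ a \defin{root direction} if it has exactly two non-zero entries, each equal to $\pm1$,
and adding it does not change $|\lambdavec|+|\muvec|-|\nuvec|$.
The two entries may belong to the same partition or to different ones.

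\smallskip
\noindent
\textbf{Main result:}
Inequality \eqref{eq:okounkov} holds for all Littlewood--Richardson coefficients
and all root directions (\cref{cor:roots}).
This is the two-variable case of \cref{thm:LR}: when the three partitions range over
intervals of Young's lattice that are products of chains,
the normalized generating polynomial of the coefficients is Lorentzian.
It also follows that \eqref{eq:okounkov} holds in an arbitrary direction $\deltavec$,
up to an explicit factor depending only on $\deltavec$,
as soon as the gaps between the parts leave room for $\deltavec$ (\cref{cor:approx}).

\smallskip
\noindent
\textbf{Second result:}
Intersecting the Littlewood--Richardson cone with a lattice box inside the dominant chamber gives
an integral polytope with the integer decomposition property (\cref{thm:idp}).
For example, if $c(\tauvec)>0$ and consecutive parts differ by at least $k-1$,
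then $\tauvec$ is a sum of $k$ triples with non-zero coefficient,
each obtained by rounding $\tauvec/k$.
When the box is a single point, the statement is the saturation theorem of Knutson and Tao,
which is used in the proof.

\smallskip
In \cref{sec:dominoes} we sharpen the inequality in root directions and extend it to all minuscule varieties,
and hence to shifted Littlewood--Richardson coefficients.
In \cref{sec:simplices} we prove the conjecture in \cite[Section 6]{A} on unimodular simplices.
We do not treat the main conjecture of \cite{A}, that integrality implies the integer decomposition property,
nor the question there on signs of Ehrhart coefficients.

The strategy of realizing multiplicities as intersection numbers of nef divisors is taken from \cite{HMMS},
and rests on the work of Br\"and\'en and Huh \cite{BH}.
The result of \cite{HMMS} was extended to parabolic Verma modules in \cite{KMS}.
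Our main theorem is proved for the Schubert coefficients of an arbitrary irreducible variety.
Coskun and Ross \cite{CR} use the Hodge index theorem to restrict such coefficients,
notably in small dimension and for Grassmannians of lines, and there is some overlap in those cases.
The new point here is that the \emph{shapes} may vary, in any rank and in all factors at once.
We make no claim of novelty for Kostka numbers of a fixed straight or skew shape.

\section{Preliminaries}

Background on Schur functions and Grassmannians can be found in \cite{Fulton}.
All varieties are over $\setC$.

\subsection{Notation}

Vectors, partitions and tuples of partitions are written in bold,
and $|\xvec|$ is the sum of the entries of $\xvec$.
Partitions are identified with their diagrams and ordered by inclusion.
Tuples are added and compared entrywise. For $\kvec\in\setN^s$, let
$\xvec^{\kvec}=\prod_j x_j^{k_j}$ and $\kvec!=\prod_j k_j!$.

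The coefficient of $s_{\nuvec}$ in $s_{\lambdavec^1}\dotsm s_{\lambdavec^m}$ is denoted
$c^{\nuvec}_{\lambdavec^1,\dots,\lambdavec^m}$.
The Gelfand--Tsetlin polytope $\polyP_{\lambdavec/\muvec,\wvec}$ consists of the real arrays with
bottom row $\muvec$ and top row $\lambdavec$ in which the row sums increase by $w_1,w_2,\dots$,
and each row $\alphavec$ is interlaced by the row $\betavec$ above it:
$\beta_1\geq\alpha_1\geq\beta_2\geq\alpha_2\geq\dotsb$.
Its number of lattice points is the skew Kostka number
\begin{equation}\label{eq:kostka}
K_{\lambdavec/\muvec,\wvec}=c^{\lambdavec}_{\muvec,(w_1),(w_2),\dots}.
\end{equation}
An integral polytope $\polyP$ has the \defin{integer decomposition property} (IDP) if, for all $k\geq1$,
each lattice point of $k\polyP$ is a sum of $k$ lattice points of $\polyP$.

\subsection{Lorentzian polynomials}

A finite set $S\subset\setN^s$ is \defin{M-convex} if for $\pvec,\qvec\in S$ and $p_i>q_i$,
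there is a $j$ with $p_j<q_j$ such that $\pvec-\evec_i+\evec_j$ and $\qvec+\evec_i-\evec_j$ are in $S$.
An M-convex set contains all lattice points of its convex hull, and
a Minkowski sum of M-convex sets is M-convex \cite[Chapter 4]{Murota}.
Hence, \emph{the convex hull of an M-convex set has the IDP}.

A homogeneous polynomial $F=\sum_{\kvec}a_{\kvec}\xvec^{\kvec}/\kvec!$ of degree $d$ with $a_{\kvec}\geq0$
is \defin{Lorentzian} if its support is M-convex and each partial derivative of order $d-2$
is a quadratic form with at most one positive eigenvalue.
The zero polynomial is allowed. We need the following facts.
\begin{enumerate}[(L1)]
\item If $H_1,\dots,H_s$ are nef divisors on an irreducible projective variety $W$,
then $\int_W(x_1H_1+\dots+x_sH_s)^{\dim W}$ is Lorentzian \cite[Theorem 4.6]{BH}.
\item Partial derivatives of Lorentzian polynomials are Lorentzian \cite[Section 2]{BH}.
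\item For $s=2$, $F$ is Lorentzian if and only if $a_{0,d},a_{1,d-1},\dots,a_{d,0}$
is log-concave with no internal zeros \cite[Section 2]{BH}.
\item If $F$ is Lorentzian and $|\kvec|=d$, then by \cite[Theorem 5.10]{BLP},
\[
a_{\kvec}\;\geq\;\prod_{j=1}^s\frac{k_j^{k_j}}{(k_j+1)^{k_j+1}}\cdot
\inf_{\xvec>0}\frac{\sum_{\pvec}a_{\pvec}\xvec^{\pvec}}{\xvec^{\kvec}}.
\]
\end{enumerate}

\subsection{Schubert varieties}

Let $\Gr(r,N)$ be the Grassmannian of $r$-dimensional subspaces of $\setC^N$.
The boundary of a partition $\lambdavec$ in the $r\times(N-r)$ rectangle is a path with $N$ steps
from the north-east to the south-west corner.
For a complete flag $F$, the \defin{Schubert cell} $X^\circ_{\lambdavec}(F)$ consists of the $U$ such that,
for every $p$, $\dim(U\cap F_p)$ is the number of vertical steps among the first $p$ steps of this path.
Its closure $X_{\lambdavec}(F)$ has codimension $|\lambdavec|$ and
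is the union of the $X^\circ_{\muvec}(F)$ with $\muvec\geq\lambdavec$.
The class of the closure is denoted $\sigma_{\lambdavec}$.
If all partitions fit in the rectangle and $\nuvec^\vee$ is the complement of $\nuvec$ rotated by $180^\circ$, then
\begin{equation}\label{eq:schubert}
c^{\nuvec}_{\lambdavec^1,\dots,\lambdavec^m}
=\int_{\Gr(r,N)}\sigma_{\lambdavec^1}\dotsm\sigma_{\lambdavec^m}\sigma_{\nuvec^\vee}.
\end{equation}

Let a connected group $G$ act transitively on a smooth projective variety $X$.
Let $f:Y\to X$ be a morphism with $Y$ irreducible and projective,
and let $Z\subset X$ be irreducible and locally closed.
\defin{Kleiman's theorem} \cite{Kleiman} states that for general $g\in G$,
the scheme $f^{-1}(gZ)$ is empty or of pure dimension $\dim Y-\codim Z$,
and that it is smooth if $Y$ and $Z$ are.
In particular, if $\codim Z=\dim Y$, then it consists of $\int_Yf^*[\overline Z]$ reduced points,
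and these avoid any given proper closed subset of $Y$.

\begin{lemma}\label{lem:incidence}
Suppose that $X=G/P$, where $G$ is reductive and $P$ is parabolic. Then
$\{(y,g)\in Y\times G : f(y)\in gZ\}$ is irreducible, of dimension $\dim Y+\dim G-\codim Z$.
\end{lemma}
\begin{proof}
The map $G\to G/P$ is Zariski locally trivial with irreducible fiber $P$.
Hence, for $x\in X$, the set $\{g: g^{-1}x\in Z\}$ is irreducible of dimension $\dim G-\codim Z$.
Local sections of $G\to G/P$ show that the variety in the statement is a
locally trivial bundle over $Y$, with this set as fiber.
\end{proof}

\section{Bar intervals and Lorentzian polynomials}

\begin{definition}[Bar interval]
A \defin{bar} is a non-empty set of consecutive boxes in a single row or a single column.
For partitions $\lvec\leq\uvec$, the interval $[\lvec,\uvec]$ is a \defin{bar interval} if
each edge-connected component of the skew shape $\uvec/\lvec$ is a bar.
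An interval of tuples of partitions is a bar interval if it is one in each position.
\end{definition}

If the bars have $m_1,\dots,m_s$ boxes, then an element $\lambdavec$ of the interval is determined by
the vector $\kvec(\lambdavec)$, where $k_j$ is the number of boxes of the $j$th bar that belong to $\lambdavec$.
Every vector with $0\leq k_j\leq m_j$ occurs.
Bar intervals are exactly the intervals in Young's lattice that are products of chains.

The following lemma turns the addition of a box to a bar into a hyperplane condition.
The map in it is the usual projection from a parabolic orbit to an orbit of the Levi factor.

\begin{lemma}\label{lem:subquotient}
Let $[\lvec,\uvec]$ be a bar interval in the $r\times(N-r)$ rectangle, with bars of sizes $m_1,\dots,m_s$.
There is an irreducible locally closed set $\Omega\subset\Gr(r,N)$ of codimension $|\lvec|$ and a morphism
\[
\varphi:\Omega\longrightarrow\proj^{m_1}\times\dots\times\proj^{m_s}
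\]
with the following property. If $\lambdavec\in[\lvec,\uvec]$ and $L_j\subset\proj^{m_j}$ are
linear subspaces of codimensions $k_j(\lambdavec)$, then $\varphi^{-1}(L_1\times\dots\times L_s)$
is a dense open subset of $X_{\lambdavec}(F')$ for some flag $F'$.
\end{lemma}
\begin{proof}
Suppose that the paths of $\lvec$ and $\uvec$ are at the same point after
$p$ steps exactly for $p=p_0,p_1,\dots,p_t$, where $0=p_0<\dots<p_t=N$.
Let $d_i$ be the number of vertical steps among the first $p_i$.
Between two consecutive meeting points, the paths either share a single step or enclose one bar.
A bar fills the rectangle spanned by its two meeting points.
Therefore, $[\lvec,\uvec]$ consists of \emph{all} partitions whose path passes through the meeting points.

Fix a flag $F$ and let
\[
\Omega=\{U : \dim(U\cap F_{p_i})=d_i \text{ for all } i\}.
\]
This set is locally closed. For any flag $F'$ with $F'_{p_i}=F_{p_i}$ for all $i$,
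it is the union of the cells $X^\circ_{\muvec}(F')$ with $\muvec\in[\lvec,\uvec]$.
It is thus a dense open subset of $X_{\lvec}(F')$, so it is irreducible of codimension $|\lvec|$.

Let the $j$th bar lie between the meeting points $i-1$ and $i$. For $U\in\Omega$, put
\[
\varphi_j(U)=(U\cap F_{p_i})/(U\cap F_{p_{i-1}})\;\subset\;F_{p_i}/F_{p_{i-1}}.
\]
The dimensions involved are constant on $\Omega$, so $\varphi_j$ is a morphism.
Its target is $\Gr(1,m_j+1)$ for a horizontal bar and $\Gr(m_j,m_j+1)$ for a vertical bar.
In both cases this is $\proj^{m_j}$, and each linear subspace is a Schubert variety for a suitable flag.

Choose such a flag in $F_{p_i}/F_{p_{i-1}}$ for each $L_j$, and let $F'$ be the complete flag in $\setC^N$
that refines $(F_{p_i})_i$ and induces these flags. For $p_{i-1}\leq p\leq p_i$, we have
\[
\dim\bigl(\varphi_j(U)\cap F'_p/F_{p_{i-1}}\bigr)=\dim(U\cap F'_p)-d_{i-1}.
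\]
So if $U\in X^\circ_{\muvec}(F')$, then $\varphi_j(U)$ lies in the Schubert cell of codimension $k_j(\muvec)$.
Consequently, $\varphi(U)\in\prod_jL_j$ if and only if $\muvec\geq\lambdavec$.
The preimage is $\Omega\cap X_{\lambdavec}(F')$, which is open in $X_{\lambdavec}(F')$ and contains its dense cell.
\end{proof}

Now let $X$ be a product of Grassmannians. Its Schubert classes $\sigma_{\lambdavec}$ are
indexed by tuples $\lambdavec$ of partitions, one for each factor.
For a morphism $f:Y\to X$ from an irreducible projective variety, let
\[
c_f(\lambdavec)=\int_Yf^*\sigma_{\lambdavec},
\]
which is zero unless $|\lambdavec|=\dim Y$.

\begin{theorem}\label{thm:main}
For every such $f$ and every bar interval $[\lvec,\uvec]$ of tuples, the polynomial
\[
\sum_{\lambdavec\in[\lvec,\uvec]}c_f(\lambdavec)\,\frac{\xvec^{\kvec(\lambdavec)}}{\kvec(\lambdavec)!}
\]
is Lorentzian.
\end{theorem}
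\begin{proof}
Let $d=\dim Y-|\lvec|$. We can assume that $d\geq0$, since the polynomial is zero otherwise.
Taking the product of the maps in \cref{lem:subquotient}, we get $\Omega\subset X$ and
$\varphi:\Omega\to\prod_j\proj^{m_j}$, with one factor for each bar.

Let $G$ be the product of the general linear groups acting on the factors of $X$, and let $M=\dim G$.
Using matrix entries as coordinates, we regard $G$ as a dense open subset of $\proj^M$.
By \cref{lem:incidence},
\[
W^\circ=\{(y,g)\in Y\times G : f(y)\in g\Omega\}
\]
is irreducible of dimension $M+d$. Embed it in $Y\times\proj^M\times\prod_j\proj^{m_j}$ by
\[
(y,g)\longmapsto\bigl(y,\;g,\;\varphi(g^{-1}f(y))\bigr),
\]
and let $W$ be the closure. This is an irreducible projective variety with $W^\circ$ as a dense open subset.
Let $A$ and $H_j$ be the pullbacks to $W$ of the hyperplane classes of $\proj^M$ and $\proj^{m_j}$.
These classes are nef.

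\smallskip
\textbf{Claim:} If $\lambdavec\in[\lvec,\uvec]$ and $\kvec=\kvec(\lambdavec)$ has sum $d$, then
\begin{equation}\label{eq:claim}
\int_WA^MH_1^{k_1}\dotsm H_s^{k_s}=c_f(\lambdavec).
\end{equation}

Apply Kleiman's theorem to the projection from $W$ to $\proj^M\times\prod_j\proj^{m_j}$.
For $(g,L_1,\dots,L_s)$ in a dense open set $T$, where $g\in G$ and $L_j$ is linear of codimension $k_j$,
the left side of \eqref{eq:claim} is the number of points of $W$ over $\{g\}\times\prod_jL_j$,
and all these points are in $W^\circ$. They correspond to the points of
\[
f^{-1}(gZ),\qquad\text{where } Z=\varphi^{-1}(L_1\times\dots\times L_s).
\]
Fix subspaces $L_j$ that occur in $T$. Then $(g,L_1,\dots,L_s)\in T$ for general $g$.
By \cref{lem:subquotient}, $Z$ is a dense open subset of a Schubert variety of class $\sigma_{\lambdavec}$.
Kleiman's theorem, now applied to $f$, shows that $f^{-1}(gZ)$ has $c_f(\lambdavec)$ points for general $g$.
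This proves the claim.

\smallskip
By (L1), the polynomial
\[
V=\frac{1}{(M+d)!}\int_W(x_0A+x_1H_1+\dots+x_sH_s)^{M+d}
\]
is Lorentzian. Since $A^{M+1}=0$ and $H_j^{m_j+1}=0$, it follows from \eqref{eq:claim} that
$\partial^MV/\partial x_0^M$ is the polynomial in the statement. It is Lorentzian by (L2).
\end{proof}

For a tuple $\tauvec=(\lambdavec^1,\dots,\lambdavec^m,\nuvec)$,
write $c(\tauvec)=c^{\nuvec}_{\lambdavec^1,\dots,\lambdavec^m}$.
From now on, the last partition in such a tuple is measured from above:
\emph{for a bar belonging to $\nuvec$, the number $k_j(\tauvec)$ counts the boxes of the bar that are not in $\nuvec$.}

\begin{theorem}\label{thm:LR}
For every bar interval $[\lvec,\uvec]$ of tuples, the polynomial
\[
\sum_{\tauvec\in[\lvec,\uvec]}c(\tauvec)\,\frac{\xvec^{\kvec(\tauvec)}}{\kvec(\tauvec)!}
\]
is Lorentzian.
\end{theorem}
\begin{proof}
Choose a rectangle that contains all partitions in $\uvec$, and let $f$ be the
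diagonal embedding of $\Gr(r,N)$ in $\Gr(r,N)^{m+1}$.
The map $\nuvec\mapsto\nuvec^\vee$ reverses inclusion and takes bar intervals to bar intervals.
The statement now follows from \eqref{eq:schubert} and \cref{thm:main}.
\end{proof}

\begin{example}\label{ex:square}
We have
\[
s_{21}^2=s_{42}+s_{411}+s_{33}+2s_{321}+s_{3111}+s_{222}+s_{2211}.
\]
Fix $\lambdavec=\muvec=(2,1)$ and let $\nuvec$ range from $(2,2)$ to $(4,2,2)$.
There are two bars, with two boxes each. The shapes $(4,2)$, $(3,2,1)$ and $(2,2,2)$ contribute,
and the polynomial is $\frac12x_1^2+2x_1x_2+\frac12x_2^2$.
\end{example}

\section{Log-concavity}

Root directions are defined for tuples $(\lambdavec^1,\dots,\lambdavec^m,\nuvec)$ as they are for triples:
two entries change by $\pm1$, and $\sum_i|\lambdavec^i|-|\nuvec|$ is preserved.

\begin{corollary}[Root directions]\label{cor:roots}
Let $\deltavec$ be a root direction. As $t$ runs over the integers for which $\tauvec+t\deltavec$ is a
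tuple of partitions, the sequence $c(\tauvec+t\deltavec)$ is log-concave with no internal zeros.
In particular, it is unimodal.
\end{corollary}
\begin{proof}
It suffices to treat a finite range $t_0\leq t\leq t_1$.
Let $\lvec$ and $\uvec$ be the entrywise minimum and maximum of $\tauvec+t_0\deltavec$ and $\tauvec+t_1\deltavec$.
These are tuples of partitions that differ in two rows.

The two rows form separate bars, except possibly when they are rows $i$ and $i+1$ of the same partition.
In that case they move in opposite directions, so at one end of the range,
part $i$ takes its smallest value $l_i$ while part $i+1$ takes its largest value $u_{i+1}$.
Thus $u_{i+1}\leq l_i$, and the rows form separate bars here as well.

The vectors $\kvec(\tauvec+t\deltavec)$ are all the vectors in $\setN^2$ with sum $t_1-t_0$.
Now apply \cref{thm:LR} and (L3).
\end{proof}

By conjugation, the same is true when two columns are varied instead of two rows.
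We record two other cases.

\begin{corollary}\label{cor:kostka}
The number of lattice points in $\polyP_{\lambdavec/\muvec,\wvec}$ is log-concave, with no internal zeros,
along every line on which two of the entries of $\lambdavec$, $\muvec$ and $\wvec$ change by $\pm1$
and $|\lambdavec|-|\muvec|-|\wvec|$ is constant.
\end{corollary}
\begin{proof}
Combine \eqref{eq:kostka} and \cref{cor:roots}.
\end{proof}

\begin{corollary}
Fix a degree $d$ and an integer $m\geq3$. The genus zero Gromov--Witten invariants
$\langle\sigma_{\lambdavec^1},\dots,\sigma_{\lambdavec^m}\rangle_d$ of $\Gr(r,N)$
satisfy the conclusion of \cref{thm:main}.
In particular, they are log-concave when boxes are moved from one row to another,
within one partition or between two.
\end{corollary}
\begin{proof}
These invariants are the numbers $c_f(\lambdavec)$ for the evaluation map
from $\overline{M}_{0,m}(\Gr(r,N),d)$ to $\Gr(r,N)^m$, and this moduli space is an
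irreducible projective variety \cite{KP}. The last statement follows as in \cref{cor:roots}.
\end{proof}

We now turn to arbitrary directions.

\begin{corollary}\label{cor:approx}
Let $\tauvec\pm\deltavec$ be tuples of partitions, with $\tauvec$ and $\deltavec$ integral.
Suppose that
\begin{equation}\label{eq:gap}
\tau_i-\tau_{i+1}\geq|\delta_i|+|\delta_{i+1}|
\end{equation}
for any two consecutive parts of any of the partitions in $\tauvec$. Then
\[
c(\tauvec+\deltavec)\,c(\tauvec-\deltavec)\;\leq\;c(\tauvec)^2\prod_{j:\,\delta_j\neq0}e^2(|\delta_j|+1)^2 .
\]
\end{corollary}
\begin{proof}
We can assume that the left side is positive.
Let $l_j=\tau_j-|\delta_j|$ and $u_j=\tau_j+|\delta_j|$.
By \eqref{eq:gap}, this defines a bar interval with one bar for each $\delta_j\neq0$,
and $k_j(\tauvec)=|\delta_j|$.
Since $\kvec(\tauvec)$ is the average of $\kvec(\tauvec+\deltavec)$ and $\kvec(\tauvec-\deltavec)$,
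we have for $\xvec>0$ that
\[
c(\tauvec+\deltavec)\,\xvec^{\kvec(\tauvec+\deltavec)}+c(\tauvec-\deltavec)\,\xvec^{\kvec(\tauvec-\deltavec)}
\;\geq\;\sqrt{c(\tauvec+\deltavec)\,c(\tauvec-\deltavec)}\;\xvec^{\kvec(\tauvec)}.
\]
For $\deltavec\neq0$, the square root is therefore a lower bound for the infimum in (L4).
The result follows from \cref{thm:LR}, as $k^k/(k+1)^{k+1}\geq 1/(e(k+1))$.
\end{proof}

Note that the factor involves neither the number nor the size of the parts of $\tauvec$.

\section{The integer decomposition property}

Let $\horn_n\subset\setR^{3n}$ be the set of triples $(\lambdavec,\muvec,\nuvec)$ of weakly decreasing vectors
that are the eigenvalues of $n\times n$ Hermitian matrices $A$, $B$ and $A+B$.
We use the following results of Klyachko, Knutson--Tao and others, as stated in \cite{FultonSurvey}.
\begin{enumerate}[(H1)]
\item Among the weakly decreasing triples with $|\lambdavec|+|\muvec|=|\nuvec|$,
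the cone $\horn_n$ is cut out by finitely many linear inequalities, the \defin{Horn inequalities}.
There are none for $n=1$.
\item If a Horn inequality is an equality, then $A$ and $B$ have a common invariant subspace
different from $0$ and $\setC^n$.
\item A triple $\tauvec$ of partitions with at most $n$ parts is in $\horn_n$ if and only if $c(\tauvec)>0$.
\end{enumerate}

\begin{definition}[Dominant box]
Let $\lvec\leq\uvec$ be triples of partitions with at most $n$ parts,
such that $u_{i+1}\leq l_i$ in each of the three positions.
Then $\{\vvec\in\setR^{3n}:\lvec\leq\vvec\leq\uvec\}$ is a \defin{dominant box}.
\end{definition}

The inequalities say that every point in the box is a triple of weakly decreasing vectors.
The lattice points of a dominant box form a bar interval in which all bars are horizontal.

\begin{lemma}\label{lem:perturb}
Let $\vvec\in\horn_n$ be non-integral, and suppose that each non-integer entry
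occurs only once in its vector. Then there is a root direction $\deltavec$,
supported on non-integer entries of $\vvec$,
such that $\vvec\pm\varepsilon\deltavec\in\horn_n$ for all small $\varepsilon>0$.
\end{lemma}
\begin{proof}
We use induction on $n$. There are two cases.

\textbf{No Horn inequality is an equality at $\vvec$.}
The trace condition shows that $\vvec$ has at least two non-integer entries.
Let $\deltavec$ be a root direction supported on two of them.
These entries are not repeated, so the vectors stay weakly decreasing under a small change,
and (H1) gives the statement.

\textbf{Some Horn inequality is an equality at $\vvec$.}
By (H2), and since the matrices are Hermitian, we have $A=A'\oplus A''$ and $B=B'\oplus B''$
with two smaller blocks. One of the blocks, say the first, carries a non-integer entry of $\vvec$,
and its eigenvalues satisfy the hypothesis of the lemma.
By induction, these eigenvalues can be moved both ways in a root direction supported on non-integer entries.
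Take the direct sum of the resulting matrices with $A''$ and $B''$.
The moved entries are not repeated in $\vvec$, so they keep their positions when $\varepsilon$ is small.
\end{proof}

\begin{theorem}\label{thm:idp}
Let $D$ be a dominant box that meets $\horn_n$.
Then $\horn_n\cap D$ is an integral polytope with the IDP.
Consequently, if $\tauvec\in kD$ and $c(\tauvec)>0$, then
\[
\tauvec=\tauvec^1+\dots+\tauvec^k,\qquad\text{where } \tauvec^j\in D \text{ and } c(\tauvec^j)>0 \text{ for all } j.
\]
\end{theorem}
\begin{proof}
By (H1), $Q=\horn_n\cap D$ is a polytope. Let $\vvec\in Q$ be non-integral.
A non-integer entry $v_i$ satisfies
\[
v_{i+1}\leq u_{i+1}\leq l_i<v_i<u_i\leq l_{i-1}\leq v_{i-1},
\]
where undefined terms are omitted. Hence \cref{lem:perturb} applies,
and the points $\vvec\pm\varepsilon\deltavec$ remain in $D$.
So $\vvec$ is not a vertex, and $Q$ is integral.

By (H3), the lattice points of $Q$ are the $\tauvec\in D$ with $c(\tauvec)>0$.
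The map $\tauvec\mapsto\kvec(\tauvec)$ is an affine isomorphism that preserves lattice points,
and it takes this set to the support of the polynomial in \cref{thm:LR}, which is M-convex.
Thus $Q$ is isomorphic to the convex hull of an M-convex set, and it has the IDP.

Finally, if $\tauvec\in kD$ and $c(\tauvec)>0$, then $\tauvec$ is a lattice point of $kQ$ by (H3).
\end{proof}

\begin{corollary}\label{cor:split}
Let $c(\tauvec)>0$ and $k\geq1$. Suppose that none of the three partitions has two parts,
equal or not, strictly between the same two consecutive multiples of $k$.
Then $\tauvec$ is a sum of $k$ triples with non-zero Littlewood--Richardson coefficient,
each obtained from $\tauvec/k$ by rounding every entry up or down.
\end{corollary}
\begin{proof}
The hypothesis says that $\lvec=\lfloor\tauvec/k\rfloor$ and $\uvec=\lceil\tauvec/k\rceil$ define a dominant box.
\end{proof}

\begin{example}
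For $k=2$, the hypothesis is that no odd part is repeated. It cannot be dropped.
The triple $\tauvec=((1,1),(1,1),(2,1,1))$ has $c(\tauvec)=1$.
A decomposition as in \cref{cor:split} must split $(2,1,1)$ into $(1,1,1)$ and $(1)$, which have odd size,
while $(1,1)$ only splits into partitions of even size.
\end{example}

\section{Dominoes and minuscule varieties}\label{sec:dominoes}

In a bar interval, each corner of a shape can grow either along its row or along its column.
At the quadratic level, both can be allowed at once, and this gives a stronger inequality.

Let $X=G/P$ be a product of minuscule flag varieties, such as Grassmannians or
maximal orthogonal Grassmannians. We can take $G$ to be simply laced.
The Schubert varieties $X_{\lambdavec}$ of codimension $|\lambdavec|$ are indexed by
the order ideals $\lambdavec$ of a finite poset \cite{TY}.
An element $a\notin\lambdavec$ is \defin{addable} if $\lambdavec+a=\lambdavec\cup\{a\}$ is an order ideal.
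Let $H$ be the sum of the Schubert divisor classes. We need three standard facts.
\begin{enumerate}[(S1)]
\item The restriction of $H$ to $X_{\lambdavec}$ is linearly equivalent to $\sum_aX_{\lambdavec+a}$,
summed over the addable elements. This is Chevalley's formula.
\item For distinct addable $a$ and $b$, we have $X_{\lambdavec+a}\cap X_{\lambdavec+b}=X_{\lambdavec+a+b}$
as schemes \cite{Ramanathan}.
\item The singular locus of $X_{\lambdavec}$ has codimension at least three.
Indeed, Schubert varieties are rationally smooth in codimension two \cite{KL},
and rationally smooth points are smooth in the simply laced case \cite{CK}.
\end{enumerate}
For $f:Y\to X$ with $Y$ irreducible and projective, define $c_f(\lambdavec)$ as before.

\begin{theorem}\label{thm:domino}
Let $|\lambdavec|=\dim Y-2$. Define a symmetric matrix $C$, indexed by the addable elements of $\lambdavec$, by
\[
C_{ab}=c_f(\lambdavec+a+b)\quad(a\neq b),\qquad C_{aa}=\sum_{a'}c_f(\lambdavec+a+a'),
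\]
where $a'$ runs over the elements that are addable to $\lambdavec+a$ but not to $\lambdavec$.
Then $C$ has at most one positive eigenvalue. In particular, $C_{ab}^2\geq C_{aa}C_{bb}$.
\end{theorem}
\begin{proof}
Resolving singularities does not change $c_f$, so assume that $Y$ is smooth.
Take a general $g\in G$ and let $S=f^{-1}(gX_{\lambdavec})$. If $S$ is empty, then $C=0$.
Otherwise, Kleiman's theorem and (S3) show that $S$ maps into the smooth locus of $gX_{\lambdavec}$,
and that $S$ is a smooth projective surface, possibly disconnected.
Each $E_a=f^{-1}(gX_{\lambdavec+a})$ is a divisor on $S$.

By (S2) and Kleiman's theorem, $E_a\cdot E_b=C_{ab}$ for $a\neq b$.
By (S1), the class $f^*H$ restricts to $\sum_bE_b$ on $S$. Applying (S1) to $\lambdavec+a$ as well, we get
\[
E_a\cdot\sum_bE_b=\int_Yf^*(H\sigma_{\lambdavec+a})=\sum_{b\neq a}C_{ab}+C_{aa}.
\]
Hence $E_a\cdot E_a=C_{aa}$, so $C$ is the intersection matrix of the $E_a$.

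It remains to compare the components of $S$.
As $g$ varies, these surfaces are the fibers of a projective morphism $\mathcal S\to G$,
where $\mathcal S$ is irreducible by \cref{lem:incidence}.
Restrict to a dense open set $G^\circ\subset G$ over which the morphism is smooth and
the fibers avoid the singular locus of $gX_{\lambdavec}$.
The $E_a$ are then the restrictions of Cartier divisors on $\mathcal S$.
In the Stein factorization $\mathcal S\to G'\to G^\circ$, the variety $G'$ is irreducible
and the first map is smooth with connected fibers.
Intersection numbers are constant in such a family.
So if $S$ has $m$ components, the intersection matrix on each of them is $C/m$.
By the Hodge index theorem on one component, $C$ has at most one positive eigenvalue.

The same then holds for each principal $2\times2$-submatrix.
As its diagonal is non-negative, its determinant cannot be positive.
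\end{proof}

For Littlewood--Richardson coefficients, the addable elements are the boxes that can be added to
$\lambdavec$ or $\muvec$, or removed from $\nuvec$.
The entry $C_{aa}$ is the sum of the coefficients obtained from the horizontal and the vertical domino
that start at $a$, where a domino is omitted if it does not yield a partition.

\begin{example}
Take $\lambdavec=\muvec=(2,1)$ and $\nuvec=(4,2,2)$, and let $a$ and $b$ be
the upper and the lower corner of $\nuvec$. Then \cref{thm:domino} gives
\[
\bigl(c^{321}_{21,21}\bigr)^2\geq c^{222}_{21,21}\,\bigl(c^{42}_{21,21}+c^{411}_{21,21}\bigr),
\]
that is, $4\geq2$, whereas \cref{ex:square} only gives $4\geq1$.
\end{example}

For a triple $\tauvec=(\lambdavec,\muvec,\nuvec)$ of strict partitions, let $c^{\mathrm{sh}}(\tauvec)$ be
the coefficient of the Schur $P$-function $P_{\nuvec}$ in $P_{\lambdavec}P_{\muvec}$.

\begin{corollary}
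If $\deltavec$ is a root direction and $\tauvec\pm\deltavec$ are triples of strict partitions, then
$c^{\mathrm{sh}}(\tauvec)^2\geq c^{\mathrm{sh}}(\tauvec+\deltavec)\,c^{\mathrm{sh}}(\tauvec-\deltavec)$.
\end{corollary}
\begin{proof}
The numbers $c^{\mathrm{sh}}$ are the structure constants of a sufficiently large
maximal orthogonal Grassmannian \cite{Pragacz}, whose order ideals are shifted diagrams.
They are therefore the numbers $c_f$ for the diagonal embedding in three copies of it,
with the third diagram complemented.
Form the triple that is the entrywise minimum of $\tauvec\pm\deltavec$ in the first two positions,
and the entrywise maximum in the third.
From this triple, $\tauvec+\deltavec$ and $\tauvec-\deltavec$ are obtained by horizontal dominoes
that start at two different addable elements $a$ and $b$, and $\tauvec$ is obtained by using both $a$ and $b$.
We can assume that $|\lambdavec|+|\muvec|=|\nuvec|$, and then \cref{thm:domino} applies.
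\end{proof}

\section{Gelfand--Tsetlin polytopes that are unimodular simplices}\label{sec:simplices}

Let the composition $\wvec'$ refine $\wvec$, and let
$P=\polyP_{\lambdavec/\muvec,\wvec}$ and $P'=\polyP_{\lambdavec/\muvec,\wvec'}$.
It is shown in \cite[Section 6]{A} that if $P'$ is integral with the IDP, then so is $P$.
The following statement is conjectured there. Its proof is independent of the previous sections.

\begin{proposition}
If $P'$ is a unimodular simplex and $P$ is non-empty, then $P$ is a unimodular simplex.
\end{proposition}
\begin{proof}
Suppose first that $\wvec'$ is obtained by splitting one part $a+b$ of $\wvec$ into $a$ and $b$.
For a pattern $T\in P$, let $\alphavec$ and $\betavec$ be the consecutive rows with $|\betavec|-|\alphavec|=a+b$
that correspond to this part. Let $\Phi(T)$ be the set of arrays obtained by inserting
a row $\gammavec$ between them, where
\[
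\alpha_j\leq\gamma_j\leq\beta_j \text{ for all } j,\qquad |\gammavec|=|\alphavec|+a.
\]
Since $\gamma_j\geq\alpha_j\geq\beta_{j+1}\geq\gamma_{j+1}$, the new row interlaces with both neighbors,
so $\Phi(T)\subset P'$.
The choice $\gammavec=(b\alphavec+a\betavec)/(a+b)$ defines a \emph{linear} map $\iota$ with $\iota(T)\in\Phi(T)$.

If $T$ is a lattice point, then $\Phi(T)$ is a lattice box sliced at an integer coordinate sum,
so it is an integral polytope.
Thus $\iota(T)$ is a convex combination of lattice points of $\Phi(T)$, and these are vertices of the simplex $P'$.
The sets $\Phi(T)$ are pairwise disjoint, so the points $\iota(T)$ lie in pairwise disjoint faces of $P'$.
They are therefore affinely independent, and so are the lattice points $T$ of $P$.
As $P$ is integral with the IDP, it is a simplex with the IDP, hence unimodular.

A general refinement is a sequence of such splittings.
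The maps $\iota$ show that all intermediate polytopes are non-empty, so the statement follows by induction.
\end{proof}

\section{Open questions}

The results above leave the following problems.

\begin{question}
Can the gap condition \eqref{eq:gap} be removed, at the cost of a larger factor that still depends only on
the non-zero entries of $\deltavec$?
\end{question}

\begin{question}
If the hive polytope of $\tauvec$ has the IDP, then $c(k\tauvec)\leq c(\tauvec)^k$.
This inequality fails in general \cite{CDW}.
\emph{Is it always true that $c(k\tauvec)\leq c(\tauvec)^{k^2}$?}
The case $c(\tauvec)=0$ is the saturation theorem, and the case $c(\tauvec)=1$ is
Fulton's conjecture, proved in \cite{KTW}.
\end{question}

\begin{question}
Is there an explicit injection on pairs of hives, or on pairs of Gelfand--Tsetlin patterns,
that proves \cref{cor:roots} or \cref{cor:kostka}? When does equality hold?
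\end{question}

\end{document}
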